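\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bk}{\mathbf{k}}

\title[Sharp null structures in two dimensions]{Sharp Null Structures for General Dispersion Relations in Two Space Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fu and Tataru proved small data scattering in $L^2(\R^2)$ for cubic equations with a null structure, when the dispersion relation $h$ is radial and degenerates on a circle. We prove it for every $h$ of finite multiplicity, and in particular for every polynomial, provided that the weight $|\det\nabla^2h|^{1/2}$ is shared evenly enough among the four interacting waves. The weight is optimal. It may be placed arbitrarily when $h$ degenerates transversally along a curve, radial or not, but this is false for general polynomials.

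The main tool is a weighted bilinear estimate. It contains the endpoint $L^{4/3}\to L^2$ restriction theorem with affine surface measure for all polynomial graphs in $\R^3$, with a constant depending only on the degree.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Cauchy problem
\begin{equation}\label{eqn}
\begin{cases}
\partial_tu-ih(D)u=A_0(D)\big(A_1(D)u\;\overline{A_2(D)u}\;A_3(D)u\big),\\
u(0)=u_0\in L^2(\R^2).
\end{cases}
\end{equation}
The dispersion relation $h$ is a real Borel function which is $C^2$ on an open set $\Omega\subset\R^2$. Waves disperse slowly where
\[
K=\det\nabla^2h
\]
is small, and the multipliers $A_j$ compensate for this. Our null condition is that, for a Borel set $Z\subset\Omega$,
\begin{equation}\label{null}
|A_j|\le 1_Z|K|^{\alpha_j},\qquad \alpha_j\ge0,\qquad \alpha_0+\alpha_1+\alpha_2+\alpha_3=\tfrac12 .
\end{equation}
The symbols need only be measurable. Constant factors in these bounds can be removed by multiplying $u$ by a constant.

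Fu and Tataru \cite{FT} proved small data scattering for $(\alpha_j)=(\frac12,0,0,0)$, and remarked that the weight can be moved to any other factor. They assume that $Z$ is a thin annulus around the unit circle and that
\begin{equation}\label{FT}
h(\xi)=\gamma(|\xi|),\qquad |\gamma'(r)|\sim1,\qquad|\gamma''(r)|\sim|r-1|^\beta
\end{equation}
for a smooth $\gamma$ and an integer $\beta\ge1$. We work under either of two more general assumptions.

\begin{enumerate}
\item[(H1)] Finite multiplicity: there is $N\ge1$ such that each of the maps
\[
\nabla h,\qquad \Psi_{y,z}(\eta)=\big(h(\eta+y)-h(\eta),\,h(\eta+z)-h(\eta)\big)\quad(y,z\in\R^2)
\]
takes any given value at no more than $N$ points where its Jacobian is nonzero. All arguments of $h$ are required to lie in $\Omega$.

\item[(H2)] Transversal degeneracy on a curve: $h\in C^\infty(\Omega)$, $Z$ is compact, $\Gamma=\{K=0\}$ is a smooth embedded curve, and $|K|\sim\operatorname{dist}(\cdot,\Gamma)^\beta$ near $\Gamma\cap Z$ for an integer $\beta\ge1$. For each $\xi\in\Gamma\cap Z$, the matrix $\nabla^2h(\xi)$ does not annihilate the tangent to $\Gamma$, and $\nabla h(\eta)\ne\nabla h(\xi)$ for all $\eta\in Z\setminus\{\xi\}$.
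\end{enumerate}

Assumption (H1) goes back to Oberlin \cite{O04,O12}. It involves no symmetry, transversality or frequency cutoff, and it prescribes nothing about the way $K$ vanishes. By B\'ezout's theorem, a polynomial of degree $d\ge2$ satisfies it on $\R^2$ with $N=(d-1)^2$. More generally, it holds whenever $h|_\Omega$ is definable in an o-minimal structure such as $\R_{\mathrm{an},\exp}$, because the fibers of a definable family have a bounded number of components \cite{DM}. This covers every real analytic $h$ near a compact set. It also covers the water-wave relations $\sqrt{|\xi|(g+\sigma|\xi|^2)\tanh(H|\xi|)}$ on all of $\R^2\setminus\{0\}$.

Assumption (H2) contains \eqref{FT}. Indeed, in that case $K=\gamma'\gamma''/r$, the tangential eigenvalue of the Hessian is $\gamma'/r$, and $|\gamma'|$ is strictly monotone on each side of $r=1$.

Our main result follows. The space $X\subset C([0,\infty);L^2)$ is defined in Section~\ref{spaces}. In the setting \eqref{FT} it is the solution space of \cite{FT}.

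\begin{theorem}[Global wellposedness and scattering]\label{main}
Assume \eqref{null} and one of the following:
\begin{enumerate}
\item[(a)] \textup{(H1)} holds, and $\frac1{12}<\alpha_j<\frac16$ for all $j$;
\item[(b)] \textup{(H2)} holds.
\end{enumerate}
Then there is $\e_0>0$ such that \eqref{eqn} has a unique solution $u\in X$ whenever $\|u_0\|_{L^2}\le\e_0$. The limit $u_+=\lim_{t\to\infty}e^{-ith(D)}u(t)$ exists in $L^2$, and both $u\in X$ and $u_+\in L^2$ are Lipschitz functions of $u_0$. In case \textup{(a)} one can take $\e_0=cN^{-1/2}$, where $c$ depends only on the $\alpha_j$.
\end{theorem}

Negative times are covered by changing the signs of $h$ and $A_0$. Part (b) contains the theorem of \cite{FT}. Part (a) rests on the next estimate.

\begin{theorem}[Weighted bilinear estimate]\label{bil}
Assume \textup{(H1)} and let $\frac1{12}<\alpha<\frac16$. If $\widehat f$ and $\widehat g$ have compact support in $\Omega$, then
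\begin{equation}\label{bileq}
\big\|\big(e^{ith(D)}|K|^{\alpha}(D)f\big)\big(e^{ith(D)}|K|^{\frac14-\alpha}(D)g\big)\big\|_{L^2(\R^3)}\le C_\alpha N^{\frac12}\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}
In particular, with an absolute constant $C$,
\begin{equation}\label{affine}
\big\|e^{ith(D)}|K|^{\frac18}(D)f\big\|_{L^4(\R^3)}\le CN^{\frac14}\|f\|_{L^2}.
\end{equation}
\end{theorem}

The bound \eqref{affine} is dual to the endpoint Stein--Tomas inequality for the affine surface measure $|K|^{1/4}d\xi$. For general polynomials it was known in weak type form \cite{O04,O12}, and on bounded sets with an $\e$ loss in the weight \cite{Li}. Remark~\ref{history} gives a fuller comparison.

The last result describes the limits of Theorem~\ref{main}.

\begin{theorem}[Sharpness]\label{sharp}\hfill
\begin{enumerate}
\item[(a)] Let $h\in C^2(\Omega)$, and let $w_0,\dots,w_3\ge0$ be continuous on $\Omega$. Suppose that $w_0w_1w_2w_3\le C|K|^{1/2}$ fails for every $C$. Then there are symbols $0\le A_j\le1_\Omega w_j$ for which \eqref{eqn} has solutions with arbitrarily small data whose $L^2$ norm blows up in finite time.
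\item[(b)] Let
\[
h(\xi)=(\xi_2-\xi_1^2)^2\prod_{m=1}^3\big((\xi_1-m)^8+\xi_2^4\big).
\]
If one of the exponents in \eqref{null} exceeds $\frac16$, then there are compactly supported symbols obeying \eqref{null}, and arbitrarily small data, for which the solution is unbounded in $L^2$.
\end{enumerate}
\end{theorem}

Thus the total weight $|K|^{1/2}$ cannot be enlarged by any unbounded factor. In particular, under (H1), a common continuous bound $|A_j|\le w$ guarantees small data scattering exactly when $w\lesssim|K|^{1/8}$. Part (b) shows that the one-sided placement of \cite{FT} does not extend to all polynomials. We do not decide whether Theorem~\ref{main}(a) holds for polynomials in the rest of the region $\max_j\alpha_j\le\frac16$.

Section~\ref{estimates} proves Theorem~\ref{bil} and the localized estimates needed under (H2). Section~\ref{quadsec} combines them into a quadrilinear bound. Theorems~\ref{main} and~\ref{sharp} are proved in Sections~\ref{mainsec} and~\ref{sharpsec}.

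\bigbreak
\noindent{\bf Notations:}
A \emph{free wave} is a function $e^{ith(D)}f$ with $f\in L^2$, and it is \emph{normalized} if $\|f\|_{L^2}=1$. A function has \emph{frequencies in $Y$} if its spatial Fourier transform vanishes off $Y$. We write $v\wedge v'=\det(v,v')$, $e_\theta=(\cos\theta,\sin\theta)$ and $h_i=\partial_ih$. The notation $A\ll B$ means $A\le cB$ for a sufficiently small constant $c$. Under (H1), implicit constants depend only on exponents. Under (H2) they may also depend on $h$ and $Z$. The constants $c,C>0$ may change from line to line.

\section{Function Spaces}\label{spaces}

As in \cite{FT}, we use the $U^p$ and $V^p$ spaces of \cite{KT,HHK}, here on the time interval $[0,\infty)$. Let $1<p<\infty$.

\begin{definition}
A $U^p$ atom is a function $\sum_{i=1}^m1_{[t_{i-1},t_i)}\phi_i$, where $0=t_0<\dots<t_m=\infty$ and $\sum_i\|\phi_i\|_{L^2}^p\le1$. The norm $\|u\|_{U^p}$ is the infimum of $\sum|c_l|$ over all expansions $u=\sum c_la_l$ into atoms. We set $\|u\|_{U^p_h}=\|e^{-ith(D)}u\|_{U^p}$ and
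\[
\|v\|_{V^p}=\|v(0)\|_{L^2}+\sup_{0\le t_0<\dots<t_m<\infty}\Big(\sum_i\|v(t_i)-v(t_{i-1})\|_{L^2}^p\Big)^{1/p}.
\]
\end{definition}

We need the following facts from \cite[Section 2]{HHK}. The space $U^p$ is complete, it embeds in $L^\infty_tL^2_x$ and in $U^q$ for $q>p$, and its elements have limits as $t\to\infty$. Bounded Fourier multipliers and cutoffs to intervals $[a,b)$ act boundedly on it. Finally,
\begin{equation}\label{VU}
\|v\|_{U^q}\lesssim\|v\|_{V^p}\qquad\text{for continuous $v$ and $p<q$.}
\end{equation}
For disjoint sets $Y_i$ and $p\ge2$, a check on atoms also gives
\begin{equation}\label{lp}
\sum_i\|1_{Y_i}(D)u\|_{U^p_h}^p\le\|u\|_{U^p_h}^p.
\end{equation}

\begin{definition}[Dyadic decomposition in the curvature]
For $k\in\Z$ let
\[
Z_k=\{\xi\in Z:2^k\le|K(\xi)|<2^{k+1}\},
\]
and let $Z_{-\infty}$ be the rest of $\R^2$. Put $P_k=1_{Z_k}(D)$. The Banach space $X$ consists of the $u\in C([0,\infty);L^2)$ with
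\[
\|u\|_X^2=\sum_{k\in\Z\cup\{-\infty\}}\|P_ku\|_{U^2_h}^2<\infty.
\]
\end{definition}

Estimates for free waves will be transferred by a variant of the interpolation argument in \cite{HHK}.

\begin{lemma}\label{transfer}
Suppose that $\|u_i\|_{L^4}\le S_i$ and $\|u_1u_2\|_{L^2}\le B$ for all normalized free waves $u_i$ with frequencies in $Y_i$, $i=1,2$. Let $0<\e<1$ and $\frac1p=\frac12-\frac\e4$. Then, for $u_i\in U^p_h$ with frequencies in $Y_i$,
\[
\|u_i\|_{L^4}\le S_i\|u_i\|_{U^p_h},\qquad
\|u_1u_2\|_{L^2}\le B^{1-\e}(S_1S_2)^\e\|u_1\|_{U^p_h}\|u_2\|_{U^p_h}.
\]
\end{lemma}

\begin{proof}
It suffices to consider atoms. The first bound follows by summing fourth powers over the time intervals. For the second, fix the two partitions and regard $u_1u_2$ as a bilinear function of the two sequences of data. Its norm from $\ell^2L^2\times\ell^2L^2$ to $L^2$ is at most $B$, by summing squares over pairs of intervals. Its norm from $\ell^4L^2\times\ell^4L^2$ to $L^2$ is at most $S_1S_2$, by H\"older's inequality. Complex interpolation finishes the proof.
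\end{proof}

\section{Linear and Bilinear Estimates}\label{estimates}

In the first part of this section we prove Theorem~\ref{bil}. We start with a bound for line integrals, which will be applied to the distribution of group velocities. Mixed norm inequalities of this kind are studied in \cite{DO}.

\begin{lemma}\label{radon}
Let $\frac18<a<\frac14$, $\frac1p=1-2a$ and $\frac1m=1-4a$. For $\rho\ge0$ on $\R^2$ put
\[
W(v)=\int_0^\pi\Big(\int_\R\rho(v+re_\theta)\,dr\Big)^2d\theta .
\]
Then $\|W\|_{L^m}\lesssim\|\rho\|_{L^p}^2$.
\end{lemma}

\begin{proof}
Let $R\rho(\theta,s)=\int\rho(se_\theta^\perp+re_\theta)\,dr$ be the Radon transform. The theorem of Oberlin and Stein \cite{OS} states, in the plane, that
\[
\|R\rho\|_{L^{q'}_\theta L^r_s}\lesssim\|\rho\|_{L^q},\qquad 1\le q<2,\quad \tfrac1r=\tfrac2q-1.
\]
For $\varphi\ge0$ we have $\int W\varphi=\iint(R\rho)^2R\varphi\,ds\,d\theta$. Apply the theorem to $\rho$ with $q=p$ and to $\varphi$ with $q=m'$. Both exponents lie in $(1,2)$. H\"older's inequality applies in $\theta$ because $2\cdot2a+(1-4a)=1$, and in $s$ because $2(1-4a)+(8a-1)=1$. Hence $\int W\varphi\lesssim\|\rho\|_{L^p}^2\|\varphi\|_{L^{m'}}$.
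\end{proof}

Fix a compact set $Y\subset\{\xi\in\Omega:K(\xi)\ne0\}$, and write
\[
Ef(t,x)=\int_Ye^{i(x\cdot\xi+th(\xi))}f(\xi)\,d\xi .
\]
The key step is an estimate in which neither function is measured in $L^2$.

\begin{proposition}\label{off}
Assume \textup{(H1)} and let $\frac18<a<\frac14$. For bounded $f,g$ on $Y$,
\begin{equation}\label{offeq}
\|Ef\,Eg\|_{L^2}\lesssim N^{\frac12}\big\||K|^{-a}f\big\|_{L^{2/(1-2a)}}\big\||K|^{a-\frac14}g\big\|_{L^{2/(1+2a)}} .
\end{equation}
\end{proposition}

\begin{proof}
We may replace $Eg$ by its conjugate. By Plancherel's theorem and duality, it is then enough to bound
\[
I=\int_Y\int_YG(\xi,\eta)f(\xi)g(\eta)\,d\xi\,d\eta,\qquad G(\xi,\eta)=F\big(h(\xi)-h(\eta),\xi-\eta\big),
\]
where $f,g\ge0$, $0\le F\in C_c(\R^3)$ and $\|F\|_{L^2}=1$.

\medbreak\noindent{\bf Step 1. A Jacobian bound.}
Put $w(\xi,\eta)=\nabla h(\xi)-\nabla h(\eta)$ and
\[
Q(\eta)=\int_Y\int_YG(\xi,\eta)^2G(\xi',\eta)^2\,|w(\xi,\eta)\wedge w(\xi',\eta)|\,d\xi\,d\xi'.
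\]
Substitute $\xi=\eta+y$ and $\xi'=\eta+z$. The wedge product becomes the Jacobian of $\Psi_{y,z}$ at $\eta$. The area formula in $\eta$ and (H1) give
\begin{equation}\label{Q}
\int_YQ(\eta)\,d\eta\le N\int F(\tau,y)^2F(\tau',z)^2\,d\tau\,d\tau'\,dy\,dz=N.
\end{equation}

\medbreak\noindent{\bf Step 2. The integral in $\xi$.}
The image of $f^2d\xi$ under $\nabla h$ has density
\[
\rho(v)=\sum_{\xi\in Y:\ \nabla h(\xi)=v}\frac{f(\xi)^2}{|K(\xi)|}.
\]
Let $W$ be as in Lemma~\ref{radon}. We claim that for every $\eta\in Y$,
\begin{equation}\label{point}
\int_YG(\xi,\eta)f(\xi)\,d\xi\le\big(8\,Q(\eta)\,W(\nabla h(\eta))\big)^{1/4}.
\end{equation}
Fix $\eta$ and omit it from the notation. We may assume that $G$ is not zero almost everywhere on $Y$. Define
\[
\nu(e)=\int_YG(\xi)^2|e\wedge w(\xi)|\,d\xi,\qquad e\in\R^2.
\]
Since $\nabla h$ is a local diffeomorphism near $Y$, the preimage of a line under $w$ is a null subset of $Y$. So $\nu$ is a norm, and $Q=\int_YG^2\nu(w)\,d\xi>0$.

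Any four vectors in the plane satisfy
\[
|e\wedge e'|\,|w\wedge w'|\le|e\wedge w|\,|e'\wedge w'|+|e\wedge w'|\,|e'\wedge w|.
\]
Integrating, we get $|e\wedge e'|\,Q\le2\nu(e)\nu(e')$. Choose $e,e'$ in the unit ball of $\nu$ so that $|e\wedge e'|$ is maximal. By Cramer's rule, that ball lies in $[-1,1]e+[-1,1]e'$. Therefore
\[
\int_0^\pi\nu(e_\theta)^{-2}\,d\theta=|\{\nu\le1\}|\le 8/Q.
\]
Polar coordinates around $\nabla h(\eta)$ and the Cauchy--Schwarz inequality now yield
\[
\int_Y\frac{f^2}{\nu(w)}\,d\xi=\int_0^\pi\frac1{\nu(e_\theta)}\int_\R\rho(\nabla h(\eta)+re_\theta)\,dr\,d\theta\le\Big(\frac{8\,W(\nabla h(\eta))}{Q}\Big)^{1/2}.
\]
Since $(\int Gf)^2\le Q\int f^2/\nu(w)$, this proves \eqref{point}.

\medbreak\noindent{\bf Step 3. The integral in $\eta$.}
Let $p,m$ be as in Lemma~\ref{radon}, so that $\frac1{4m}=\frac14-a$. Combine \eqref{Q} and \eqref{point} with H\"older's inequality for $\frac14+\frac1{4m}+(\frac12+a)=1$. This gives
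\[
I\lesssim N^{\frac14}\Big(\int_YW(\nabla h)^m|K|\,d\eta\Big)^{\frac1{4m}}\big\||K|^{a-\frac14}g\big\|_{L^{2/(1+2a)}}.
\]
By the area formula and Lemma~\ref{radon}, the middle factor is $\lesssim N^{\frac14-a}\|\rho\|_{L^p}^{1/2}$. The sum defining $\rho$ has at most $N$ terms, so
\[
\int\rho^p\le N^{p-1}\int_Yf^{2p}|K|^{1-p}\,d\xi .
\]
That is, $\|\rho\|_{L^p}^{1/2}\le N^a\||K|^{-a}f\|_{L^{2p}}$, and \eqref{offeq} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bil}]
Take \eqref{offeq} with parameter $a$, and take it again with parameter $a'$ and with $f,g$ exchanged. Apply bilinear complex interpolation of weighted Lebesgue spaces \cite[Theorems 4.4.1 and 5.5.3]{BL}, giving the two estimates the proportions $\frac{a'}{a+a'}$ and $\frac a{a+a'}$. Both Lebesgue exponents become $2$, and we obtain
\[
\|Ef\,Eg\|_{L^2}\lesssim N^{\frac12}\big\||K|^{-\alpha}f\big\|_{L^2}\big\||K|^{\alpha-\frac14}g\big\|_{L^2},\qquad\alpha=\frac a{4(a+a')}.
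\]
As $a,a'$ range over $(\frac18,\frac14)$, the number $\alpha$ ranges over $(\frac1{12},\frac16)$. The constant does not depend on $Y$, so we may exhaust $\{K\ne0\}$ by compact sets and use Fatou's lemma. This gives \eqref{bileq}, and \eqref{affine} is the case $\alpha=\frac18$, $f=g$.
\end{proof}

\begin{remark}\label{history}
Estimates like \eqref{affine} were first obtained by Kenig, Ponce and Vega \cite{KPV}. For surfaces of revolution see \cite{Sh,CKZ07}. Carbery, Kenig and Ziesler \cite{CKZ13} treated homogeneous polynomials and asked for a constant depending only on the degree. Palle \cite{Pa} treated mixed homogeneous surfaces. Li \cite{Li} handled all compact smooth surfaces with $|K|^{1/8+\e}$ in place of $|K|^{1/8}$, and left open whether the loss is needed for polynomials. Estimate \eqref{affine} answers both questions. Without a hypothesis such as (H1) it is false, even for smooth $h$ \cite{Li}.

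The closest result is that of Oberlin \cite{O04,O12}, who proved the $L^{4/3}\to L^{2,\infty}$ restriction estimate under multiplicity hypotheses. The change of variables in Step 1 is his. The new point is the family \eqref{offeq}, which places $L^2\times L^2$ in the interior of an interpolation range.
\end{remark}

\begin{remark}
The interval in Theorem~\ref{bil} is optimal. Suppose $\Omega$ and $h|_\Omega$ are bounded and $K\ne0$. Taking $\widehat f,\widehat g\ge0$ and integrating over a small ball around the origin, we see that \eqref{bileq} forces $|K|^\alpha\in L^2(\Omega)$. Now let $n=\xi_2-\xi_1^2$, and let $h=\varphi(n)=|\log n|^{-1/4}$ on $\{|\xi_1|<1,\ 0<n<e^{-2}\}$. This function is definable in $\R_{\mathrm{an},\exp}$, and
\[
|K|=2|\varphi'\varphi''|\sim n^{-3}|\log n|^{-5/2}.
\]
So \eqref{bileq} fails for $\alpha\ge\frac16$, and by symmetry for $\alpha\le\frac1{12}$.
\end{remark}

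\bigskip

In the second part of the section we assume (H2). Since $h$ is only smooth, we argue without Theorem~\ref{bil}. Call $\delta=2^{k/\beta}\lesssim1$ the \emph{scale} of $Z_k$. A \emph{$\delta$-wave} is a function with frequencies in $Z_k$.

Near a point of $\Gamma\cap Z$, translate and rotate so that the point is $0$ and $\Gamma=\{\xi_2=b(\xi_1)\}$, with $b(0)=b'(0)=0$. Then $h_{11}(0)\ne0$. Otherwise $K(0)=0$ would give $h_{12}(0)=0$ as well, contrary to (H2). We use the coordinates
\[
\xi=(s,b(s)+n).
\]
Their Jacobian is $1$, and $|K|\sim|n|^\beta$. A \emph{patch} is a disc around such a point, small enough for the local arguments below to hold on a large fixed multiple of it. Fix finitely many patches covering $\Gamma\cap Z$. By compactness there is $r_0>0$ with the following property. If $\xi\in Z_k$ and $2^k\ll1$, then $B(\xi,100r_0)$ lies in a patch, and
\begin{equation}\label{far}
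|\nabla h(\xi)-\nabla h(\eta)|\gtrsim1\qquad\text{for }\eta\in Z,\ |\xi-\eta|\ge r_0 .
\end{equation}

\begin{proposition}\label{str}
A normalized free $\delta$-wave $u$ satisfies $\|u\|_{L^4}\lesssim\delta^{-\beta/8}$.
\end{proposition}

\begin{proof}
For $\delta\sim1$ this is the classical Strichartz estimate. For $\delta\ll1$ we may work in one patch. Let $\chi$ be a smooth cutoff to it, and let $\psi\in C_c^\infty(\R\setminus\{0\})$. By the $TT^*$ argument it suffices to show, uniformly in $v\in\R^2$ and $|t|\ge1$, that
\begin{equation}\label{disp}
\Big|\iint e^{it\Phi}\chi\,\psi(n/\delta)\,ds\,dn\Big|\lesssim\delta^{-\beta/2}|t|^{-1},\qquad\Phi=h(\xi)-v\cdot\xi .
\end{equation}
The amplitude is bounded in $W^{1,1}$. So one integration by parts suffices unless $v$ is close to $\nabla h(0)$.

In the remaining case $|\Phi_{ss}|\sim1$, and $\Phi_s$ vanishes on a smooth curve $s=s(n)$. By stationary phase \cite{St}, the integral of $e^{it\Phi}\chi$ in $s$ is $|t|^{-1/2}e^{it\phi(n)}$ times an amplitude bounded in $C^1_n$, where $\phi(n)=\Phi(s(n),n)$. Direct computation gives
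\[
\phi'=h_2-v_2,\qquad \phi''=\frac{\Phi_{ss}\Phi_{nn}-\Phi_{sn}^2}{\Phi_{ss}}=\frac K{\Phi_{ss}}+B\phi',\qquad B=\frac{b''h_{22}}{\Phi_{ss}}.
\]
Introduce a new variable $y(n)$ with $y''=By'$ and $y'(0)=1$. Then $y'\sim1$, and
\[
\Big|\frac{d^2\phi}{dy^2}\Big|=\frac{|K|}{|\Phi_{ss}|\,(y')^2}\sim\delta^\beta
\]
on the support of $\psi(n/\delta)$. The amplitude has bounded variation, so van der Corput's lemma gives \eqref{disp}.
\end{proof}

\begin{proposition}\label{loc}
There is $c>0$ with the following properties. Let $u$ and $v$ be normalized free waves of scales $\delta_1\le\delta_2$, with frequencies in $Y_1\subset Z_{k_1}$ and $Y_2\subset Z_{k_2}$.
\begin{enumerate}
\item[(i)] If $Y_1,Y_2$ lie in one patch and $\operatorname{dist}(Y_1,Y_2)\ge\lambda\gg\delta_2$, then $\|uv\|_{L^2}\lesssim(\delta_1/\lambda)^{1/2}$.
\item[(ii)] If $\delta_1\ll1$ and $\operatorname{dist}(Y_1,Y_2)\ge r_0$, then $\|uv\|_{L^2}\lesssim\delta_1^c$.
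\item[(iii)] In all cases, $\|uv\|_{L^2}\lesssim\delta_2^{-\beta/4}(\delta_1/\delta_2)^c$.
\end{enumerate}
\end{proposition}

In the radial setting, Proposition~\ref{str} and part (iii) are proved in \cite{FT}.

\begin{proof}
Put $F(\xi)=h(\xi)+h(\eta)$, where $\eta=\zeta-\xi$. Let $J(\cdot,\zeta)$ be the density of the image under $F$ of Lebesgue measure on $Y_1\cap(\zeta-Y_2)$. Plancherel's theorem and the Cauchy--Schwarz inequality give the standard bound $\|uv\|_{L^2}^2\lesssim\|J\|_{L^\infty}$.

If $Y_1$ and $Y_2$ lie in one patch, then
\[
F_s=(\nabla h(\xi)-\nabla h(\eta))\cdot(1,b'(s)),
\]
and $F_{ss}$ is close to $2h_{11}(0)$. Hence
\begin{equation}\label{J}
J(\tau,\zeta)=\int_{|n|\lesssim\delta_1}\sum_s|F_s(s,n)|^{-1}\,dn,
\end{equation}
where the sum is over the at most two solutions of $F=\tau$ with $\xi\in Y_1$ and $\eta\in Y_2$.

\medbreak\noindent{\bf Proof of (i).}
Since $b'$ is small and $\lambda\gg\delta_2$, the vector $\xi-\eta$ is almost horizontal. As $h_{11}(0)\ne0$, it follows that $|F_s|\gtrsim\lambda$. So $J\lesssim\delta_1/\lambda$.

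\medbreak\noindent{\bf Proof of (ii).}
We may assume that $Y_1$ lies in a patch. For $\delta_1\ll\lambda\le1$, split $u=\sum_iu_i$ by restricting the frequency to $i\lambda\le s<(i+1)\lambda$. There are $O(\lambda^{-1})$ pieces, and
\[
|u|^2\le D_u+R_u,\qquad D_u=3\sum_i|u_i|^2,\qquad R_u=\sum_{|i-i'|\ge2}|u_iu_{i'}|.
\]
By (i), $\|R_u\|_{L^2}\lesssim\delta_1^{1/2}\lambda^{-3/2}$. The frequencies of $u_i$ lie in a set of diameter $O(\lambda)$, and $|\nabla F|\gtrsim1$ by \eqref{far}. So $J\lesssim\lambda$ for the pair $u_i,v$, and $\int D_u|v|^2\lesssim\lambda$. Taking $\lambda=\delta_1^{1/5}$ and using Proposition~\ref{str}, we get
\begin{equation}\label{one}
\|uv\|_{L^2}^2\lesssim\lambda+\delta_1^{1/2}\lambda^{-3/2}\|v\|_{L^4}^2\lesssim\delta_1^{1/5}\delta_2^{-\beta/4}.
\end{equation}
This suffices if $\delta_2\sim1$. Otherwise decompose both waves in this way, with $\lambda=\delta_2^{1/4}$. The pointwise bound $|uv|^2\le D_u|v|^2+|u|^2D_v+R_uR_v$ gives
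\begin{equation}\label{two}
\|uv\|_{L^2}^2\lesssim\lambda+\delta_2\lambda^{-3}\lesssim\delta_2^{1/4}.
\end{equation}
The geometric mean of \eqref{one} and \eqref{two}, with proportions $\frac1{\beta+1}$ and $\frac\beta{\beta+1}$, proves (ii).

\medbreak\noindent{\bf Proof of (iii).}
If $\delta_1\sim\delta_2$, use Proposition~\ref{str}. If $\delta_1\ll\delta_2$, cut $Y_1$ and $Y_2$ into $O(1)$ sets of diameter at most $r_0$. By (ii) we may assume that both lie in one patch.

We first show that in a patch
\begin{equation}\label{vel}
|\nabla h(\xi)-\nabla h(\eta)|\gtrsim|n(\eta)|^{\beta+1}\qquad\text{if }|n(\xi)|\ll|n(\eta)|.
\end{equation}
Since $h_{11}\ne0$, the pair $(h_1,\xi_2)$ is a coordinate system, and $h_1$ is a parameter on $\Gamma$. Write $h_2=G(h_1)$ on $\Gamma$, with $G$ smooth. For fixed $h_1$, the derivative of $h_2$ in $\xi_2$ is $K/h_{11}$, which has constant sign on each side of $\Gamma$. Integration gives $|h_2-G(h_1)|\sim|n|^{\beta+1}$. Since $G$ is Lipschitz, \eqref{vel} follows.

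Let $s(n)$ be the zero of $F_s(\cdot,n)$, and put $\phi(n)=F(s(n),n)$. Then $s'(n)$ is bounded, and
\[
|F_s|\sim|s-s(n)|\sim|F-\phi(n)|^{1/2}.
\]
Fix a small constant $c_1$. If every solution in \eqref{J} has $|s-s(n)|\ge c_1\delta_2$, then $J\lesssim\delta_1/\delta_2$. Otherwise the point $\eta=\zeta-\xi(s(n),n)$ has distance $\sim\delta_2$ from $\Gamma$ for one value $|n|\lesssim\delta_1$. Since $\delta_1\ll\delta_2$, the same holds for all these values. Where $F_s=0$ we have $|F_n|\sim|\nabla h(\xi)-\nabla h(\eta)|$. So \eqref{vel} gives $|\phi'|\gtrsim\delta_2^{\beta+1}$ on the whole interval of integration, and
\[
J\lesssim\int_{|n|\lesssim\delta_1}|\tau-\phi(n)|^{-1/2}\,dn\lesssim\big(\delta_1\delta_2^{-\beta-1}\big)^{1/2}.
\]
In both cases $J\lesssim\delta_2^{-\beta/2}(\delta_1/\delta_2)^{1/2}$.
\end{proof}

We can now state the estimate that controls the nonlinearity. Put
\[
\Lambda(v_0,v_1,v_2,v_3)=\int_0^\infty\!\!\int_{\R^2}\overline{v_0}\,v_1\overline{v_2}\,v_3\,dx\,dt .
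\]
For $\bk=(k_0,\dots,k_3)\in\Z^4$ let $\Delta=\max_jk_j-\min_jk_j$. In case (b) of Theorem~\ref{main} we set $N=1$ from now on.

\begin{proposition}\label{quad}
Under the hypotheses of Theorem~\ref{main} there are $p\in(2,4)$ and $c>0$ such that, whenever each $v_j$ has frequencies in $Z_{k_j}$,
\[
|\Lambda(v_0,v_1,v_2,v_3)|\lesssim N\,2^{-c\Delta}\prod_{j=0}^32^{-\alpha_jk_j}\|v_j\|_{U^p_h}.
\]
\end{proposition}

\section{Proof of Proposition \ref{quad}}\label{quadsec}

Let $\frac1p=\frac12-\frac\e4$ with $\e$ small, and normalize $\|v_j\|_{U^p_h}=1$. Let $l_1\le l_2\le l_3\le l_4$ be the numbers $k_j$ in increasing order.

\medbreak\noindent{\bf Case (a).}
Choose $\sigma$ and $\e$ so that
\[
\max_j|\alpha_j-\tfrac18|<(1-\e)\sigma,\qquad\sigma<\tfrac1{24}.
\]
Use Theorem~\ref{bil} with $\alpha=\frac18\pm\sigma$, and then Lemma~\ref{transfer}. This gives
\[
\|v_iv_j\|_{L^2}\lesssim N^{\frac12}\,2^{-(k_i+k_j)/8}\,2^{-(1-\e)\sigma|k_i-k_j|}.
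\]
Pairing $l_1$ with $l_4$ and $l_2$ with $l_3$, we obtain
\[
|\Lambda|\lesssim N\,2^{-\sum_jk_j/8}\,2^{-(1-\e)\sigma L},\qquad L=l_4-l_1+l_3-l_2=\sum_j|k_j-l_2|.
\]
Since the numbers $\alpha_j-\frac18$ add up to zero,
\[
\sum_j(\alpha_j-\tfrac18)k_j=\sum_j(\alpha_j-\tfrac18)(k_j-l_2)\le L\max_j|\alpha_j-\tfrac18|.
\]
As $L\ge\Delta$, the proposition follows in this case.

\medbreak\noindent{\bf Case (b).}
Let $\delta_j=2^{k_j/\beta}$ and $\delta=\max_j\delta_j$. Since $\sum\alpha_jk_j\le l_4/2$, it suffices to prove
\begin{equation}\label{goal}
|\Lambda|\lesssim\delta^{-\beta/2}\big(\min_j\delta_j/\delta\big)^c.
\end{equation}
By Lemma~\ref{transfer} and Proposition~\ref{str}, parts (ii) and (iii) of Proposition~\ref{loc} hold in $U^p_h$ with a smaller $c$, once $\e$ is small. Part (i) holds in $U^p_h$ with the loss of a factor $\mu^{-C\e}$, where $\mu$ is the smaller scale.

Fix a large constant $C_0$. If $l_3\ge l_4-C_0$, then (iii) and the pairing used above give \eqref{goal}. Otherwise the symmetries of $|\Lambda|$ allow us to assume that $v_0$ has the scale $\delta$ and that $\delta_1,\delta_2,\delta_3\ll\delta$. By (iii), any frequency restriction $v_l'$ of $v_l$, with $l\in\{1,2,3\}$, satisfies
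\begin{equation}\label{pair}
\|v_l'v_0\|_{L^2}\lesssim\delta^{-\beta/4}(\delta_l/\delta)^c.
\end{equation}
We need a matching bound for the other two factors.

Cut each of $v_1,v_2,v_3$ into $O(1)$ pieces whose frequency sets have diameter at most $r_0$, and keep the same names for the pieces. Suppose that the sets of $v_i$ and $v_j$ are $r_0$ apart. Then (ii) gives $\|v_iv_j\|_{L^2}\lesssim\min(\delta_i,\delta_j)^c$, and \eqref{goal} follows from \eqref{pair}.

In the remaining case, the frequencies $\xi^1,\xi^2,\xi^3$ and $\xi^0=\xi^1-\xi^2+\xi^3$ lie in one patch. Their coordinates satisfy
\begin{align*}
n^0&=n^1-n^2+n^3+b(s^1)-b(s^2)+b(s^3)-b(s^1-s^2+s^3)\\
&=O(\delta_1+\delta_2+\delta_3)+O(|s^1-s^2|\,|s^3-s^2|).
\end{align*}
Only $|n^0|\sim\delta$ contributes to $\Lambda$. This forces
\[
\max(|s^1-s^2|,|s^3-s^2|)>2\lambda,\qquad\lambda=c_1\delta^{1/2},
\]
for a small constant $c_1$. If $C_0$ is large, then also $\lambda\gg\delta_1,\delta_2,\delta_3$.

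Let $v_{j,i}$ be the part of $v_j$ with $i\lambda\le s<(i+1)\lambda$, and let $v^*_{1,i}=\sum_{|i'-i|\le1}v_{1,i'}$. We have shown that
\begin{equation}\label{split}
\Lambda=\sum_{|i-i'|\ge2}\big(\Lambda(v_0,v_{1,i'},v_{2,i},v_3)+\Lambda(v_0,v^*_{1,i},v_{2,i},v_{3,i'})\big).
\end{equation}
There are $O(\lambda^{-1})$ indices. So the matrix $|i-i'|^{-1/2}1_{i\ne i'}$ has norm $O(\lambda^{-1/2})$ on $\ell^2$. By \eqref{lp}, each sequence $(\|v_{j,i}\|_{U^p_h})_i$ has $\ell^2$ norm $O(\lambda^{-\e/4})$. For $j\in\{1,3\}$ and $\mu=\min(\delta_j,\delta_2)$, part (i) therefore gives
\[
\sum_{|i-i'|\ge2}\|v_{j,i'}v_{2,i}\|_{L^2}\lesssim\mu^{\frac12-C\e}\lambda^{-1}\lesssim\mu^{\frac14}\delta^{-\frac12}\lesssim\delta^{-\beta/4}(\mu/\delta)^{\frac14}.
\]
Here we used that $\e$ is small and $\beta\ge1$. In each term of \eqref{split}, estimate the other two factors by \eqref{pair}. This proves \eqref{goal}.\qed

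\section{Proof of the Main Theorem}\label{mainsec}

For $v_1,v_2,v_3\in X$ and $\bk\in\Z^4$, put $z_j=A_j(D)P_{k_j}v_j$ and
\[
\cN_\bk(t)=\int_0^te^{i(t-t')h(D)}A_0(D)P_{k_0}(z_1\overline{z_2}z_3)(t')\,dt'.
\]
By Lemma~\ref{transfer}, together with \eqref{affine} or Proposition~\ref{str},
\begin{equation}\label{L4}
\|P_kv\|_{L^4}\lesssim N^{\frac14}2^{-k/8}\|P_kv\|_{U^p_h}.
\end{equation}
Hence $z_1\overline{z_2}z_3\in L^{4/3}$. By duality, $\cN_\bk$ is a well defined continuous function with values in $L^2$.

The duality of $\ell^{p'}$ and $\ell^p$ shows that
\[
\|e^{-ith(D)}\cN_\bk\|_{V^{p'}}\le\sup_a\big|\Lambda\big(A_0(D)^*P_{k_0}e^{ith(D)}a,z_1,z_2,z_3\big)\big|,
\]
where $a$ ranges over $U^p$ atoms. Since $p'<2<p$, Proposition~\ref{quad}, \eqref{null} and \eqref{VU} give
\begin{equation}\label{block}
\|\cN_\bk\|_{U^2_h}\lesssim N\,2^{-c\Delta}\prod_{j=1}^3\|P_{k_j}v_j\|_{U^2_h}.
\end{equation}
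Now $\Delta\ge\frac13\sum_{j=1}^3|k_j-k_0|$. So the sum of the right side over $k_1,k_2,k_3$ is bounded by a product of three convolutions of an $\ell^1$ sequence with an $\ell^2$ sequence. It follows that $\cN=\sum_\bk\cN_\bk$ converges in $X$, and
\begin{equation}\label{tri}
\|\cN(v_1,v_2,v_3)\|_X\lesssim N\|v_1\|_X\|v_2\|_X\|v_3\|_X.
\end{equation}

By a solution of \eqref{eqn} in $X$ we mean a solution of
\begin{equation}\label{duh}
u=e^{ith(D)}u_0+\cN(u,u,u).
\end{equation}
If the symbols are bounded and have bounded support, as in case (b), the nonlinearity is locally Lipschitz on $L^2$ by Bernstein's inequality. Then $\cN$ is the ordinary Duhamel integral, and solutions are unique even in $C_tL^2_x$.

\begin{proof}[Proof of Theorem~\ref{main}]
We have $\|e^{ith(D)}u_0\|_X\le\|u_0\|_{L^2}$. If $N\e_0^2\ll1$, then by \eqref{tri} the right side of \eqref{duh} is a contraction on the ball of radius $2\e_0$ in $X$. Its fixed point is Lipschitz in $u_0$. Each function $e^{-ith(D)}P_ku$ has a limit as $t\to\infty$, and the tails of the sum over $k$ are small uniformly in $t$. So $u_+$ exists. It is a bounded linear function of $u\in X$, hence Lipschitz in $u_0$.

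For uniqueness in all of $X$, let $u,\tilde u\in X$ be solutions which agree on $[0,T]$, where $T\ge0$. Put $I=[T,T+\tau)$, $w=1_I(u-\tilde u)$ and
\[
\omega(\tau)=\sup_{k\in\Z}2^{k/8}\big(\|P_ku\|_{L^4(I\times\R^2)}+\|P_k\tilde u\|_{L^4(I\times\R^2)}\big).
\]
By \eqref{L4} the terms in this supremum are dominated by a fixed $\ell^2$ sequence. Hence $\omega(\tau)\to0$ as $\tau\to0$. We have
\[
w=1_I\big(\cN(w,u,u)+\cN(\tilde u,w,u)+\cN(\tilde u,\tilde u,w)\big).
\]
The bound \eqref{block} applies to these terms, as its proof did not use continuity of the inputs. Using H\"older's inequality and \eqref{L4} in place of Proposition~\ref{quad}, we can also bound each block by $C2^{C\Delta}\omega(\tau)\|P_{k_j}w\|_{U^2_h}$, where $j$ is the position of $w$. A geometric mean close to \eqref{block} is still summable. It gives $\|w\|_X\le C\omega(\tau)^c\|w\|_X$, with $C$ independent of $\tau$. Thus $w=0$ for small $\tau$, and $u=\tilde u$ by continuity.
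\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{sharpsec}

\noindent{\bf Part (a).}
Put $w=w_0w_1w_2w_3$. The sets $\{w>n|K|^{1/2}\}$ are open and nonempty. After passing to a subsequence, we can choose points $\xi^n$ in them which are the centers of disjoint discs in $\Omega$.

Let $\ell_n$ be the affine Taylor polynomial of $h$ at $\xi^n$, and let $\mu_1,\mu_2$ be the eigenvalues of the Hessian there. Consider the rectangle centered at $\xi^n$ with sides $ra$ and $r/a$ along the eigenvectors. On it,
\[
|h-\ell_n|\le\tfrac18r^2\big(|\mu_1|a^2+|\mu_2|a^{-2}\big)+o(r^2)\qquad(r\to0).
\]
The infimum of the bracket over $a$ is $2|K(\xi^n)|^{1/2}$. Choosing first $a$ and then $r$, we find a rectangle $B_n$ on which
\[
|h-\ell_n|\le\lambda_n:=w(\xi^n)|B_n|/n,\qquad w_j\ge\tfrac12w_j(\xi^n),
\]
and whose concentric triple lies in the $n$-th disc. Set $A_j=\frac12\sum_nw_j(\xi^n)1_{B_n}$.

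Functions with frequencies in $B_n$ form an invariant subspace for \eqref{eqn}. The operator $e^{it\ell_n(D)}$ is a translation times a phase, so it can be factored out. The equation becomes
\[
\partial_tu=i(h-\ell_n)(D)u+\kappa G,\qquad G=1_{B_n}(D)(|u|^2u),\qquad\kappa=w(\xi^n)/16.
\]
This is a locally Lipschitz ODE on that subspace. We apply the concavity argument of Levine \cite{Le}. Let $M=\|u\|_{L^2}^2$, $H=\|u\|_{L^4}^4$ and $y=H/M$. Then
\[
M'=2\kappa H,\qquad H'\ge4\|G\|_{L^2}\big(\kappa\|G\|_{L^2}-\lambda_nM^{1/2}\big),\qquad H\le\|G\|_{L^2}M^{1/2}.
\]
While $\kappa y\ge4\lambda_n$, these relations give $H'\ge3\kappa H^2/M$, and hence $y'\ge\kappa y^2$. So if $\kappa y(0)\ge4\lambda_n$, the solution cannot be global, and its $L^2$ norm blows up in finite time.

For $\widehat{u_0}=\e|B_n|^{-1/2}1_{B_n}$ we have $y(0)=c_0\e^2|B_n|$, with an absolute constant $c_0$. Blowup therefore occurs with $\e^2=64/(c_0n)$, which tends to zero.

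The argument only needs $A_1,A_2,A_3$ to be constant, and at least $\frac12w_j(\xi^n)$, on each $B_n$. So it also applies to the exact model of \cite{FT}, where these symbols equal $1$ near the circle.

\medbreak\noindent{\bf Part (b).}
The example uses a thin neighborhood of a parabola. Palle \cite{Pa} found the corresponding obstruction for mixed norm Strichartz estimates.

Let $\alpha=\alpha_{j_*}>\frac16$. Label the four points $(m,0)$, $0\le m\le3$, as $p_0,\dots,p_3$ in such a way that $p_{j_*}=0$ and $p_0+p_2=p_1+p_3$. Put $A_j=|K|^{\alpha_j}1_{B(p_j,1/4)}$. These symbols have disjoint supports. So the solution of \eqref{eqn} is exactly
\[
u(t)=e^{ith(D)}\big(u_0+T_t(u_0,u_0,u_0)\big),
\]
where
\[
T_t(f_1,f_2,f_3)=\int_0^te^{-it'h(D)}A_0(D)(z_1\overline{z_2}z_3)\,dt',\qquad z_j=A_j(D)e^{it'h(D)}f_j.
\]
It suffices to show that the trilinear norms of $T_t$ on $L^2$ are unbounded. Indeed, the uniform boundedness principle then gives $f_1,f_2,f_3$ with $\sup_t\|T_t(f_1,f_2,f_3)\|_{L^2}=\infty$. We may assume that $f_j$ has frequencies in $B(p_j,1/4)$, and take $u_0=\e(f_1+f_2+f_3)$.

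For small $r>0$ put $n=\xi_2-\xi_1^2$ and
\[
E_{j_*}=\{|\xi_1|\le r,\ r^4\le n\le2r^4\},\qquad E_j=p_j+[r,7r]\times[r^2,7r^2]\quad(j\ne j_*).
\]
Then $|E_{j_*}|\sim r^5$, the other three sets have measure $\sim r^3$, and $|h|\lesssim r^8$ on all four.

Near the origin $h=gn^2$ with $g$ smooth and positive. Thus $K=-8g^2n+O(n^2)$, and $|K|\sim r^4$ on $E_{j_*}$. For $j\ne j_*$, the functions $r^{-8}h(p_j+(rx,r^2y))$ converge locally in $C^2$ to a positive multiple of $x^8+y^4$. Hence $|K|\sim r^{10}$ on $E_j$.

Consider the parallelograms $\xi^0+\xi^2=\xi^1+\xi^3$ with $\xi^j\in E_j$. Choose any $\xi^{j_*}\in E_{j_*}$, and choose the two adjacent vertices in $p_j+[2r,3r]\times[2r^2,3r^2]$. The opposite vertex then lies in its set $E_j$. So these parallelograms have measure $\gtrsim r^{11}$.

Take $\widehat{f_j}=1_{E_j}$ and $t=cr^{-8}$, with $c$ so small that all the phases stay near zero. Then
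\[
\frac{|\langle T_t(f_1,f_2,f_3),f_0\rangle|}{\prod_j\|f_j\|_{L^2}}\gtrsim\frac{r^{-8}\;r^{4\alpha+10(\frac12-\alpha)}\;r^{11}}{r^7}=r^{1-6\alpha}.
\]
This tends to infinity as $r\to0$.\qed

\end{document}
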